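\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Hel}{\mathrm{Hel}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Bin}{\mathrm{Bin}}

\title{Derandomizing Data Stream Sketches in Optimal Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Streaming algorithms are commonly designed with a fully random hash function $h:[n]\to\{0,1\}^\ell$. It is then removed either by Nisan's generator, which multiplies the space by $\log n$, or by an analysis tailored to the algorithm. We show that a constant factor in space suffices whenever the output does not depend on the order of the stream.
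\begin{enumerate}
\item We give an explicit pseudorandom generator with error $\eps$ and seed length $O(S+\ell+\log n+\log^2(1/\eps))$ for all functions that have read-once branching programs of width $2^S$ in every order of their variables. This is optimal for $\eps\ge 2^{-\sqrt{S+\ell+\log n}}$. For polynomial width and constant error the seed has $O(\log n)$ bits. To our knowledge, the best previous bound for this class was Nisan's $O(\log^2 n)$.
\item Consequently one hash family, stored in $O(S+\ell+\log n)$ bits, replaces the random oracle in every order-invariant $S$-bit streaming algorithm and approximately preserves its whole output distribution. This covers every linear sketch with independent columns, as well as MinHash and HyperLogLog. The space-optimal $L_p$ estimation bound of Kane, Nelson, and Woodruff is a special case.
\item For word-sized hash values and any constant $\gamma>0$, the hash function can instead be evaluated in $O(1)$ worst-case time from $O((S+\log n)^{1+\gamma})$ bits.
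\end{enumerate}
\end{abstract}

\section{Introduction}

A streaming algorithm reads a long sequence of updates $(i,v)$, with keys $i\in[n]$, and keeps a summary much smaller than the data. Most such summaries rely on hashing. A linear sketch for a norm \cite{AMS,Indyk} adds $v$ times a random column determined by $h(i)$. MinHash \cite{Broder} keeps the smallest hash values it has seen, and HyperLogLog \cite{HLL} keeps a maximum in each of several buckets. These algorithms are easiest to analyze when $h$ is a \emph{random oracle}, meaning a uniformly random function. Such a function is far too large to store.

Indyk \cite{Indyk} gave the standard remedy. His sketch does not depend on the order of the updates, so for the analysis one may sort the stream by key. The algorithm then reads each hash value once, and Nisan's pseudorandom generator (PRG) \cite{Nisan} applies. An $S$-bit algorithm becomes an $O(S\log n)$-bit algorithm.

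Kane, Nelson, and Woodruff \cite{KNW} removed this loss for $L_p$ estimation, $0<p<2$, using a new estimator and an analysis of $p$-stable sums under limited independence. They also sharpened the generic PRG, and expressed the hope that other streaming algorithms could be derandomized more cheaply as well. Since then, lossless derandomizations have been found one algorithm at a time, while general frameworks for designing sketches still assume the oracle and refer to Nisan's generator \cite{PW}.

We show that the loss can be removed for all of these sketches at once. Indyk's argument uses the fact that the algorithm can read the hash values in \emph{some} order. We use the fact that it can read them in \emph{every} order.

\subsection{Results and Techniques}

The following definition isolates the property that we need.

\begin{definition}\label{def:width}
Let $f$ be a function on $\Sigma^n$, with any range, and let $I\subseteq[n]$. Assignments $x,x'\in\Sigma^I$ are \emph{equivalent} if $f(x,z)=f(x',z)$ for all $z\in\Sigma^{[n]\setminus I}$. The \emph{all-order width} of $f$ is the maximum over $I$ of the number of equivalence classes.
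\end{definition}

Thus $f$ has all-order width at most $2^S$ exactly when it has a read-once branching program of width $2^S$ in every variable order. An example is $f(x)=\sum_i f_i(x_i)$, with the sum taken in any commutative semigroup of size $2^S$. A random $h:[n]\to\Sigma$ \emph{$\eps$-fools} $f$ if $f(h(1),\dots,h(n))$ is within statistical distance $\eps$ of the value of $f$ on a uniform input.

\begin{figure}[t]
\centering\small
\begin{tabular}{|l|l|l|}
\hline
Source & Functions fooled & Seed length\\
\hline
\cite{Nisan} & width $2^S$ in one known order & $O(S\log n)$\\
\cite{Armoni,KNW} & width $2^S$ in one known order & $O(S\log n/\log(2S/\log n))$\\
\cite{GKM} & sums in an abelian group of size $2^S$ & $O(S\log^2 S)$\\
\cite{GMRZ} & integer sums of $\{0,1\}$-valued $f_i(x_i)$ & $O(\log n)$\\
\hline
Theorem~\ref{thm:main} & all-order width $2^S$ & $O(S)$\\
Theorem~\ref{thm:fast} & all-order width $2^S$, with $O(1)$ evaluation time & $O(S^{1+\gamma})$\\
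Theorem~\ref{thm:lower} & all-order width $2^S$ & $\Omega(S)$\\
\hline
\end{tabular}
\caption{Seed lengths for constant error, $\ell=O(\log n)$, and $\log n\le S\le n$.}\label{fig:table}
\end{figure}

\subsubsection{An optimal generator}

Our main result is the following. Figure~\ref{fig:table} compares it with earlier bounds.

\begin{theorem}\label{thm:main}
Let $n,\ell,S\ge1$ and $0<\eps<1/2$, and put $s=S+\ell+\log n+\log^2(1/\eps)$. There is a family of functions $h:[n]\to\{0,1\}^\ell$, indexed by seeds of $O(s)$ bits, that $\eps$-fools every function of all-order width at most $2^S$. Given the seed and $i$, the value $h(i)$ can be computed in space $O(s)$ and time $\poly(s)$.
\end{theorem}

For programs that read in one known order, an $O(S)$-bit seed is available when $n=\poly(S)$, by the work of Nisan and Zuckerman \cite{NZ}. The closest earlier results for large $n$ concern sums. Gopalan, Meka, Reingold, and Zuckerman \cite{GMRZ} obtained seed length $O(\ell+\log n+\log^2(1/\eps))$ for integer sums of $\{0,1\}$-valued functions, which is one case of Theorem~\ref{thm:main}. Gopalan, Kane, and Meka \cite{GKM} fool every character of a sum in an abelian group. Running their generator with error $\eps2^{-S}$ gives the third row of the table, and Jayaram and Woodruff \cite{JW} applied it to linear sketches. Our proof uses no Fourier analysis and needs no group structure.

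The terms $S$, $\ell$, and $\log n$ are all necessary (Theorem~\ref{thm:lower}). We do not obtain the ideal dependence $\log(1/\eps)$ on the error. For groups and exponentially small $\eps$, the bound of \cite{GKM} remains better.

\subsubsection{Why limited independence suffices}

We hash the keys into groups, and divide each group into levels of geometrically decreasing size. Each resulting \emph{cell} gets its own $16$-wise independent function. We prove that polynomially many cells, in $S+\ell+\log n$ and $1/\eps$, fool every function of small all-order width. Known generators can then recycle the randomness of the cells.

The proof replaces truly random values by hashed values one level at a time, and treats the deeper levels as noise. It has three parts.

First, the class of an assignment to $T\gg S$ keys holds only $S$ bits. So for most of these keys, a change of value is masked by the randomness of the other $T-1$. If $d$ disjoint sets of keys each mask the same change, a coupling argument reduces its effect to $O(1/d)$ in squared Hellinger distance.

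Second, the deeper levels contain many such sets, although they were chosen by a weak hash function. This gives each key a weight that bounds its effect. The weights do not depend on the hash function, and a cell has small expected weight.

Third, we expand the error made in one cell over a dyadic decomposition of the keys. Low-order terms vanish by limited independence. The remainder is a sum of products, and we smooth each factor with a separate portion of the noise. The error of a cell is then a high power of its weight, so it can be summed over all cells. This expansion plays the role that Taylor's theorem plays in \cite{KNW}.

\subsubsection{Other results: constant time and streaming algorithms}

Theorem~\ref{thm:fast} gives $O(1)$ evaluation time with a slightly longer seed. Section~\ref{sec:streams} deduces the general derandomization theorem for streams. It shows that Indyk's original $L_p$ algorithm runs in optimal space with its estimator unchanged. It also gives an entropy estimator, with no oracle, within a factor $O(\log(1/\eps))$ of the lower bound in \cite{KNW}. Our results do not cover algorithms whose output depends on the order of the stream.

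\subsection{Other Previous Work}

Hashing into buckets and using limited independence within them is a standard design; see \cite{MZ,GMRZ}. Assigning some variables pseudorandomly while the others act as noise goes back to Ajtai and Wigderson \cite{AW} and was developed in \cite{GMRTV,HLV,FK}. Forbes and Kelley \cite{FK} fool programs that read in a single unknown order. That class is larger than ours, and their seed has $O(\log^3 n)$ bits for polynomial width. Order-invariant streaming computation was studied by Feldman et al.\ \cite{MUD}.

Fast substitutes for a random oracle were given by Dahlgaard et al.\ \cite{DKRT} for statistics such as MinHash and HyperLogLog, and by Kacham et al.\ \cite{KPTW} through a variant of Nisan's generator. Newman's argument \cite{Newman} shortens the seed of any algorithm, but it needs a table of hash functions that a small-space algorithm cannot store.

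Lemma~\ref{lem:couple} adapts Mineka's coupling \cite{Mineka}. The halving step in Lemma~\ref{lem:weights} follows Clarkson's sampling method \cite{Clarkson}. The dyadic expansions resemble estimates from rough path theory \cite{Lyons}. Section~\ref{sec:fast} combines sample-then-extract \cite{Vadhan} with a decomposition of G\"o\"os et al.\ \cite{GLMWZ}.

\subsection{Notation}

Logarithms are base $2$. Adding dummy variables, we assume $n=2^L$ with $L\ge1$. For a vector $w$ and a set $J$, let $w(J)=\sum_{i\in J}w_i$. A $q$-wise independent function has independent uniform values on any $q$ distinct inputs.

Fix $f$. For a signed measure $\alpha$ on $\Sigma^I$, and for probability measures $\nu,\nu'$ on $\Sigma^I$, define
\[
\|\alpha\|=\sum_C|\alpha(C)|,\qquad \Hel^2(\nu,\nu')=\sum_C\Big(\sqrt{\nu(C)}-\sqrt{\nu'(C)}\Big)^2\le2,
\]
where $C$ ranges over the equivalence classes. When $I=[n]$, the quantity $\|\nu-\nu'\|$ is twice the statistical distance between the two distributions of $f$.

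We write $\alpha\alpha'$ for the product of measures on disjoint sets of keys. The class of a concatenation $(x,y)$ is determined by the classes of $x$ and $y$, since we can exchange the two parts one at a time. Hence
\begin{equation}\label{eq:submult}
\|\alpha\alpha'\|\le\|\alpha\|\,\|\alpha'\|.
\end{equation}
For the same reason, multiplying both arguments of $\Hel^2$ by a probability measure does not increase it. Recall also that $\Hel^2$ is jointly convex. Finally, $\delta_{i,x}$ is the point mass giving key $i$ the value $x$.

\section{Hashing with Limited Independence}\label{sec:core}

\subsection{The Hash Family}

Throughout this section $s$ is an integer larger than a sufficiently large absolute constant. We assume that $n$, $|\Sigma|$, and the all-order width of $f$ are all at most $2^s$.

\begin{theorem}\label{thm:core}
Let $2\le k\le s$ and $B\ge s^{20}$. The function $h$ of Figure~\ref{fig:hash} fools $f$ with error at most
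\[
B\,(s^{20}/B)^{k/2}+2^{-s}.
\]
In particular, for $k=4$ the error is at most $s^{40}/B+2^{-s}$.
\end{theorem}

\begin{figure}[h]
\centering
\fbox{\parbox{6in}{\small
\begin{enumerate}
\item Choose mutually independent, $4k$-wise independent functions
\[
g:[n]\to[B],\qquad u_b:[n]\to\{0,1\}^L,\qquad H_{b,j}:[n]\to\Sigma\qquad(b\in[B],\ 0\le j\le L).
\]
\item The \emph{group} of key $i$ is $g(i)$. Its \emph{level} $\lambda(i)$ is the number of trailing zeros of $u_{g(i)}(i)$.
\item Set $h(i)=H_{g(i),\lambda(i)}(i)$.
\end{enumerate}}}
\caption{The hash family. The keys with group $b$ and level $j$ form the \emph{cell} $(b,j)$.}\label{fig:hash}
\end{figure}

Note that the pairs $(g(i),\lambda(i))$ of any $4k$ distinct keys are independent.

\subsection{Hiding a Change of Value}

A \emph{move} is a triple $(i,x,x')\in[n]\times\Sigma^2$, and $i$ is its key. A \emph{pack} is a set of moves with distinct keys. A pack $P$ defines the probability measure
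\[
\nu_P=\prod_{(i,x,x')\in P}\tfrac12(\delta_{i,x}+\delta_{i,x'}).
\]
We say that $P$ \emph{hides} $(i,x,x')$ if $i$ is not a key of $P$ and $\|(\delta_{i,x}-\delta_{i,x'})\nu_P\|\le1$.

\begin{lemma}\label{lem:entropy}
In any pack $P$, all but at most $6s$ moves $a$ are hidden by $P\setminus\{a\}$.
\end{lemma}
\begin{proof}
Sample from $\nu_P$ using independent fair bits $\beta_a$, and let $C$ be the class of the sample. By independence, the mutual informations satisfy $\sum_a I(\beta_a;C)\le H(C)\le s$. If $a$ is not hidden, the two conditional laws of $C$ given $\beta_a$ are at $\ell_1$ distance more than $1$. Each is then at distance more than $1/2$ from their average. Pinsker's inequality gives $I(\beta_a;C)\ge1/(8\ln2)>1/6$.
\end{proof}

\begin{lemma}\label{lem:couple}
Suppose that a pack $\Gamma$ does not use the key $i$ and contains $d\ge0$ disjoint packs that hide $(i,x,x')$. Then $\Hel^2(\delta_{i,x}\nu_\Gamma,\delta_{i,x'}\nu_\Gamma)\le4/(d+1)$.
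\end{lemma}
\begin{proof}
We may assume that $\Gamma$ is the union of the $d$ packs. For each of these packs $P$ there is a coupling $(Y_P,Y'_P)$, with both marginals $\nu_P$, under which $(x,Y_P)$ is equivalent to $(x',Y'_P)$ with probability at least $1/2$. Call $P$ \emph{successful} when this happens. Draw the pairs independently, and for each $P$ toss a fair bit that selects $Y_P$ on $0$ and $Y'_P$ on $1$. The selected assignment has law $\nu_\Gamma$.

Condition on all the pairs and on the bits of the unsuccessful packs. Let $\beta\in\{0,1\}^r$ be the remaining bits. If $\beta'$ arises from $\beta$ by changing one $0$ to $1$, then the assignments described by $(x,\beta)$ and $(x',\beta')$ are equivalent. The graph between two consecutive layers of the cube is connected. So for $1\le N\le r$, all $(x,\beta)$ with $|\beta|=N-1$ and all $(x',\beta')$ with $|\beta'|=N$ lie in a single class $C_N$. This is trivially true for $N=0$ and $N=r+1$ too.

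The two conditional laws are therefore the images of $1+\Bin(r,\frac12)$ and $\Bin(r,\frac12)$ under $N\mapsto C_N$. The mass functions $\pi,\pi'$ of these two variables satisfy
\[
\pi(N)+\pi'(N)=2^{-r}\binom{r+1}{N},\qquad \frac{\pi(N)-\pi'(N)}{\pi(N)+\pi'(N)}=\frac{2N-r-1}{r+1}.
\]
Their squared Hellinger distance is thus at most $\sum_N(\pi-\pi')^2/(\pi+\pi')=2/(r+1)$. Since $r$ stochastically dominates $\Bin(d,\frac12)$, we have $\E[2/(r+1)]\le4/(d+1)$. Joint convexity finishes the proof.
\end{proof}

\subsection{Noise from the Deeper Levels}

Fix a level $j\in\{0,\dots,L\}$, and put
\[
p=2^{-j-1},\qquad R=4s^2,\qquad T=48s.
\]
For the analysis only, give every key $i$ a uniform pair $(x_i,x'_i)\in\Sigma^2$ and a uniform \emph{color} in $[R]$, all independently. Let $\Gamma_c$ be the pack of moves $(i,x_i,x'_i)$ with $\lambda(i)>j$ and color $c$, and write $\nu_c=\nu_{\Gamma_c}$. Averaged over the pairs and colors, $\nu_1\cdots\nu_R$ is the uniform distribution on assignments to the keys of level greater than $j$.

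\begin{lemma}\label{lem:weights}
There are weights $w_1,\dots,w_n\ge0$, independent of all the random choices, such that $p\,w([n])\le3s^7$ and the following holds. Except with probability $sB(2s^5/B)^k+2^{-2s}$, every color $c$ and every key $i$ of level $j$ satisfy
\begin{equation}\label{eq:smooth}
\E_{x,x'}\,\Hel^2(\delta_{i,x}\nu_c,\delta_{i,x'}\nu_c)\le w_i,
\end{equation}
where $x,x'\in\Sigma$ are independent and uniform.
\end{lemma}
\begin{proof}
For $j=L$, take $w_i=2$. Now let $j<L$, so that $\Pr[\lambda(i)>j]=p$. For a set $A$ of moves, let $\vol(A)=|A|/|\Sigma|^2$. The moves with a given key have volume $1$.

\medskip\noindent\emph{The weights.}
Let $A_0$ be the set of all moves. While $p\,\vol(A_t)\ge s^7$, define $A_{t+1}\subseteq A_t$ as follows. Draw $T$ independent uniform moves from $A_t$. A move $a\in A_t$ belongs to $A_{t+1}$ if the probability that they have distinct keys and hide $a$ is less than $1/2$.

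Among $T+1$ independent uniform moves from $A_t$, two share a key with probability at most $\binom{T+1}2/\vol(A_t)\le1/8$. Given that none do, Lemma~\ref{lem:entropy} and symmetry show that the last $T$ fail to hide the first with probability at most $6s/(T+1)\le1/8$. Markov's inequality now gives $\vol(A_{t+1})\le\vol(A_t)/2$. So the process ends at some $t^*\le L$, with $p\,\vol(A_{t^*})<s^7$. Set
\[
\omega(a)=\frac{32RT^2}{p\,\vol(A_t)}\quad\text{for }a\in A_t\setminus A_{t+1},\ t<t^*,\qquad\quad\omega(a)=2\quad\text{for }a\in A_{t^*},
\]
and let $w_i=\E_{x,x'}\,\omega(i,x,x')$. Then $p\,w([n])\le32RT^2L+2s^7\le3s^7$. It remains to bound the squared Hellinger distance of each move $a$ with key at level $j$ by $\omega(a)$. This is trivial on $A_{t^*}$.

\medskip\noindent\emph{A sufficient condition.}
Fix $t<t^*$ and $a\in A_t\setminus A_{t+1}$. Call a sequence of $r\le T$ moves \emph{promising} if appending $T-r$ independent uniform moves of $A_t$ yields $T$ moves with distinct keys that hide $a$, with probability at least $\frac12-\frac r{4T}$. The empty sequence is promising, and a promising sequence of length $T$ hides $a$.

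For a promising sequence of length $r<T$, let $F\subseteq A_t$ consist of the moves that extend it to a promising sequence. Averaging over the next move gives
\[
\vol(F)\ge\vol(A_t)/(4T).
\]
There are at most $2^{3s}$ moves, so only $2^{O(s^2)}$ sets $F$ arise in this way. Suppose that
\begin{equation}\label{eq:net}
|\Gamma_c\cap F|\ge\frac{p\,\vol(F)}{2R}\qquad\text{for all these $F$ and all colors $c$.}
\end{equation}
Put $d=\lfloor p\,\vol(A_t)/(8RT^2)\rfloor$. We can build $d$ disjoint packs in $\Gamma_c$ that hide $a$, one move at a time. Indeed, before each step fewer than $dT$ moves have been used, while $|\Gamma_c\cap F|\ge dT$. Lemma~\ref{lem:couple} then gives the bound $4/(d+1)\le\omega(a)$. So it suffices to prove \eqref{eq:net}.

\medskip\noindent\emph{The groups spread out each $A_t$.}
Let $G_b$ be the set of moves whose key is in group $b$. We claim that, except with probability $sB(2s^5/B)^k$,
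\begin{equation}\label{eq:spread}
\vol(A_t\cap G_b)\le\vol(A_t)/s^5\qquad\text{for all $t<t^*$ and all $b$.}
\end{equation}
Let $z_i\in[0,1]$ be the volume of the moves of $A_t$ with key $i$, and let $z=\sum_iz_i\ge s^7$. Consider the sum of $z_{i_1}\cdots z_{i_k}$ over ordered $k$-tuples of distinct keys in group $b$. Its expectation is at most $(z/B)^k$. If \eqref{eq:spread} fails for $(t,b)$, the sum is at least $(z/s^5-k)^k\ge(z/(2s^5))^k$. Markov's inequality and a union bound prove the claim.

\medskip\noindent\emph{The union bound over $F$.}
Fix $g$ satisfying \eqref{eq:spread}, and fix $F$ and $c$. The variables $Z_b=|\Gamma_c\cap F\cap G_b|$ are now independent. Each is a sum of pairwise independent indicators, so $\E Z_b^2\le(\E Z_b)^2+\E Z_b$. Their total mean is $\zeta=p\,\vol(F)/R\ge s^7/(4TR)$. By \eqref{eq:spread}, $\E Z_b\le4T\zeta/s^5$. Therefore
\[
\sum_b\E Z_b^2\le\zeta^2\Big(\frac{4T}{s^5}+\frac{4TR}{s^7}\Big)=\frac{960\,\zeta^2}{s^4}.
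\]
Since $Z_b\ge0$, we have $\E e^{-\tau Z_b}\le\exp(-\tau\E Z_b+\tau^2\E Z_b^2/2)$ for $\tau\ge0$. Optimizing over $\tau$ gives
\[
\Pr\Big[\sum_bZ_b<\zeta/2\Big]\le\exp\Big(-\frac{\zeta^2}{8\sum_b\E Z_b^2}\Big)\le e^{-s^4/7680}.
\]
Summed over the $2^{O(s^2)}$ choices of $F$ and $c$, this is at most $2^{-2s}$.
\end{proof}

\subsection{Replacing One Cell}

In this subsection $I$ is a fixed set of keys, and $(X_i)_{i\in I}$ are $4k$-wise independent uniform elements of $\Sigma$. For $J\subseteq[n]$, let $\mu_J$ be the uniform measure on $\Sigma^{J\cap I}$, and let $\delta_J$ be the point mass at $(X_i)_{i\in J\cap I}$. Put $\Delta_J=\delta_J-\mu_J$ and $\Delta_i=\Delta_{\{i\}}$. We expand $\delta_J=\prod_i(\mu_{\{i\}}+\Delta_i)$, and name its linear part and its tails:
\[
\Lambda_J=\sum_{i\in J\cap I}\Delta_i\,\mu_{J\setminus\{i\}},\qquad
D^{(\kappa)}_J=\sum_{\substack{U\subseteq J\cap I\\|U|\ge\kappa}}\mu_{J\setminus U}\prod_{i\in U}\Delta_i .
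\]
Thus $D^{(1)}_J=\Delta_J=\Lambda_J+D^{(2)}_J$.

A dyadic interval $J$ of length $2^t$ has \emph{height} $t$. If $t\ge1$, its halves are denoted by $J^-$ and $J^+$. Call a random variable \emph{quadratic on $J$} if it is a sum of functions that each depend on at most two of the $X_i$ with $i\in J\cap I$.

The next lemma bounds the full effect of a block of keys by a quantity that limited independence controls.

\begin{lemma}\label{lem:first}
Let $\sigma_0,\dots,\sigma_L$ be probability measures on sets of keys that are disjoint from each other and from $I$. Suppose that each, in place of $\nu_c$, satisfies \eqref{eq:smooth} for all $i\in I$. Then for every dyadic $J$ there is a variable $Q_J\ge0$, quadratic on $J$, with
\[
\|\Delta_J\,\sigma_0\cdots\sigma_L\|^2\le Q_J,\qquad \E Q_J\le150(L+1)^3\,w(J\cap I).
\]
\end{lemma}
\begin{proof}
We start with the linear part. Fix $J$ and $c\in\{0,\dots,L\}$. Let $\pi$ and $\pi_i$ be the vectors of class probabilities of $\mu_J\sigma_c$ and $\delta_{i,X_i}\mu_{J\setminus\{i\}}\sigma_c$, respectively. With all operations taken coordinatewise, put $\psi_i=\sqrt{\pi_i}-\sqrt\pi$. Convexity and \eqref{eq:smooth} give $\E|\psi_i|_2^2\le w_i$.

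We have $\pi_i-\pi=2\sqrt\pi\,\psi_i+\psi_i^2$, and the left side has mean zero. Subtract the means, sum over $i\in J\cap I$, and apply Cauchy--Schwarz to get
\[
\|\Lambda_J\sigma_c\|\le2\Big|\sum_i(\psi_i-\E\psi_i)\Big|_2+\sum_i\big(|\psi_i|_2^2+\E|\psi_i|_2^2\big).
\]
Add the square of the first term to the second term, and let $\rho_J$ be the sum of the results over $c$. Then $\rho_J\ge0$ is quadratic on $J$. Using pairwise independence for the expectation, we obtain
\begin{equation}\label{eq:linear}
\|\Lambda_J\sigma_c\|\le\sqrt{\rho_J}+\rho_J\quad\text{for all }c,\qquad\quad\E\rho_J\le6(L+1)\,w(J\cap I).
\end{equation}

Let $V_J=\sum_{K\subseteq J}\rho_K$, summed over dyadic $K$, and let $Q_J=25LV_J$. This variable has the stated expectation. For $J$ of height $t$, put $r_J=\|\Delta_J\sigma_0\cdots\sigma_t\|\le2$. We prove $r_J\le5\sqrt{LV_J}$ by induction on $t$, which gives the lemma.

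The tail $D^{(2)}_J$ vanishes at height $0$. At larger heights, expanding $\delta_J=\delta_{J^-}\delta_{J^+}$ gives
\[
D^{(2)}_J=D^{(2)}_{J^-}\,\delta_{J^+}+\mu_{J^-}D^{(2)}_{J^+}+\Lambda_{J^-}\Delta_{J^+}.
\]
So $D^{(2)}_J$ is a sum, over dyadic $K\subseteq J$ of positive height, of $\Lambda_{K^-}\Delta_{K^+}$ times a probability measure. If $K$ has height $t'$, attach $\sigma_{t'}$ to the factor $\Lambda_{K^-}$, and attach $\sigma_0,\dots,\sigma_{t'-1}$ to the factor $\Delta_{K^+}$. By \eqref{eq:submult}, \eqref{eq:linear}, and induction,
\begin{align*}
r_J&\le\sqrt{\rho_J}+\rho_J+\sum_K\big(\sqrt{\rho_{K^-}}+\rho_{K^-}\big)\,r_{K^+}\\
&\le\sqrt{V_J}+2V_J+5\sqrt L\,\Big(\sum_K\rho_{K^-}\Big)^{1/2}\Big(\sum_KV_{K^+}\Big)^{1/2}\\
&\le\sqrt{V_J}+(2+5L)V_J .
\end{align*}
The last step uses $\sum_KV_{K^+}\le LV_J$. If $5\sqrt{LV_J}\ge2$, the claim follows from $r_J\le2$. Otherwise the last line is at most $(2+2\sqrt L)\sqrt{V_J}\le5\sqrt{LV_J}$.
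\end{proof}

We next express the higher tails through the differences $\Delta_J$.

\begin{lemma}\label{lem:expand}
For $1\le\kappa\le k$ and dyadic $J$, there is a list $\mathcal L_\kappa(J)$ of tuples $(J_1,\dots,J_r)$ of disjoint dyadic subintervals of $J$, each with $r\le\max\{1,2\kappa-2\}$, such that
\[
D^{(\kappa)}_J=\sum_{\mathcal L_\kappa(J)}\pm\,\Delta_{J_1}\cdots\Delta_{J_r}\,\mu_{J\setminus(J_1\cup\dots\cup J_r)}.
\]
The list may have repetitions, and does not depend on $I$ or $X$. Moreover, let $M=2kL$, and let $v\in\mathbb R^n_{\ge0}$ satisfy $M^2v([n])\le1$. Then
\begin{equation}\label{eq:list}
\sum_{\mathcal L_\kappa(J)}\sqrt{v(J_1)\cdots v(J_r)}\le M^{\kappa-1}v(J)^{\kappa/2}.
\end{equation}
\end{lemma}
\begin{proof}
For $\kappa=1$, take the single tuple $(J)$. For $\kappa\ge2$, we claim that
\begin{equation}\label{eq:tail}
D^{(\kappa)}_J=\sum_{K\subseteq J}\mu_{J\setminus K}\Bigg(\sum_{a=1}^{\kappa-1}D^{(a)}_{K^-}D^{(\kappa-a)}_{K^+}-\sum_{a=2}^{\kappa-1}D^{(a)}_{K^-}D^{(\kappa+1-a)}_{K^+}\Bigg),
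\end{equation}
where $K$ ranges over dyadic intervals of positive height.

The term of a set $U$ occurs on the right only if $|U|\ge2$ and $K$ is the smallest dyadic interval containing $U$. Suppose $U$ has $y\ge1$ elements in $K^-$ and $z\ge1$ in $K^+$. The first inner sum counts it once for each $a$ with
\[
\max\{1,\kappa-z\}\le a\le\min\{y,\kappa-1\}.
\]
The second inner sum counts the same range without its first element. So the coefficient is $1$ if the range is nonempty, which happens exactly when $y+z\ge\kappa$, and is $0$ otherwise. This proves \eqref{eq:tail}.

All superscripts on the right of \eqref{eq:tail} are less than $\kappa$, so substitution defines the lists inductively. Tuples from the first inner sum have length at most $(2a-1)+(2(\kappa-a)-1)=2\kappa-2$. Tuples from the second have length at most $(2a-2)+(2(\kappa+1-a)-2)=2\kappa-2$.

By induction, a product in the first inner sum contributes at most $M^{\kappa-2}v(K)^{\kappa/2}$ to \eqref{eq:list}. A product in the second contributes at most $M^{\kappa-1}v(K)^{(\kappa+1)/2}$, which is no larger. Since $\kappa/2\ge1$, the intervals $K$ of any one height satisfy $\sum_Kv(K)^{\kappa/2}\le v(J)^{\kappa/2}$. There are at most $2k$ products for each $K$, and at most $L$ heights. This gives \eqref{eq:list}.
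\end{proof}

\subsection{Putting the Analysis Together}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
For $0\le j\le L+1$, let hybrid $j$ use $h$ on the keys of level less than $j$, and independent uniform values on all other keys. Hybrid $0$ is uniform, and hybrid $L+1$ is $h$.

To compare hybrids $j$ and $j+1$, condition on $g$, on the $u_b$, and on the pairs and colors used in Lemma~\ref{lem:weights}. Both hybrids become product measures over the cells of level at most $j$, multiplied by $\nu_1\cdots\nu_R$. We exchange the $B$ cells of level $j$ one at a time.

Let $I$ be the cell $(b,j)$, and let $X_i=H_{b,j}(i)$. In the expansion of $\delta_{[n]}$, the terms of degrees $1,\dots,k-1$ have mean zero. By \eqref{eq:submult}, exchanging this cell therefore changes the measure, in the norm $\|\cdot\|$, by at most
\[
e_b=\big\|\E_X\,D^{(k)}_{[n]}\,\nu_1\cdots\nu_R\big\|.
\]

Suppose that \eqref{eq:smooth} holds, and expand $D^{(k)}_{[n]}$ by Lemma~\ref{lem:expand}. A term has at most $2k$ factors $\Delta_{J_a}$, and $2k(L+1)\le R$. So we can give each factor its own $L+1$ colors and apply Lemma~\ref{lem:first} to it. The resulting variables $Q_{J_a}$ are quadratic on disjoint intervals. Hence $4k$-wise independence gives $\E\prod_aQ_{J_a}=\prod_a\E Q_{J_a}$. By \eqref{eq:submult} and Jensen's inequality,
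\begin{equation}\label{eq:cell}
e_b\le\sum_{\mathcal L_k([n])}\ \prod_{a=1}^r\sqrt{150(L+1)^3\,w(J_a\cap I)}.
\end{equation}

The right side is a nonnegative function of $I$ alone, because the weights were fixed in advance. Each key lies in $I$ with probability at most $2p/B$, and any $4k$ of these events are independent. Put $v_i=300(L+1)^3p\,w_i/B$. Lemma~\ref{lem:weights} gives
\[
M^2v([n])\le4s^4\cdot900(s+1)^3s^7/B\le s^{15}/B\le1 .
\]
By Jensen's inequality again and \eqref{eq:list}, the unconditional expectation of the right side of \eqref{eq:cell} is at most
\[
\sum_{\mathcal L_k([n])}\sqrt{v(J_1)\cdots v(J_r)}\le(s^{15}/B)^{k/2}.
\]

When \eqref{eq:smooth} fails, we bound the statistical distance between the two hybrids by $1$. Summing over cells and levels, the total error is at most
\[
(L+1)\Big(B(s^{15}/B)^{k/2}+sB(2s^5/B)^k+2^{-2s}\Big)\le B(s^{20}/B)^{k/2}+2^{-s}.\qedhere
\]
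\end{proof}

\section{Shortening the Seed}

The descriptions of the functions $u_b$ and $H_{b,j}$ are still too long to store. However, for fixed $g$ the value of $f$ can be computed by a branching program that reads them once, in the order
\begin{equation}\label{eq:order}
u_1,H_{1,0},\dots,H_{1,L},\quad u_2,H_{2,0},\dots,H_{2,L},\quad\dots
\end{equation}
The program remembers only the current $u_b$ and the class of the assignment made so far. The class of the assignment to a single group can be computed in the same way.

\subsection{An Optimal Generator}

We use two known constructions. Their linear-space implementations are given in \cite[Appendix A.3]{KNW}.

\begin{theorem}[\cite{NZ,Armoni,GUV,KNW}]\label{thm:tools}
Let $\eta=2^{-O(\sqrt s)}$.
\begin{enumerate}
\item[(a)] There is a generator with an $O(s)$-bit seed and any prescribed output length $\poly(s)$ that preserves, within statistical distance $\eta$, the final state of every read-once branching program of width $2^{O(s)}$ reading the output in order.
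\item[(b)] For $\kappa\le N=O(s)$ there is a map $E:\{0,1\}^N\times\{0,1\}^{O(\sqrt s)}\to\{0,1\}^{\lfloor\kappa/2\rfloor}$ such that $E(Z,y)$ is $\eta$-close to uniform whenever $Z$ has min-entropy at least $\kappa$ and $y$ is independent and uniform.
\end{enumerate}
In both cases each output bit is computable in space $O(s)$ and time $\poly(s)$.
\end{theorem}

We also need the basic step of the Nisan--Zuckerman generator.

\begin{lemma}[\cite{NZ}]\label{lem:recycle}
Suppose that a branching program reads $N$ independent uniform blocks and has at most $2^\sigma$ states between blocks. Suppose that $E(Z,y)$ is $\eta$-close to a uniform block whenever $Z$ is uniform on a set of density at least $\eta2^{-\sigma}$ and $y$ is independent and uniform. Then for independent uniform $Z,y_1,\dots,y_N$, using the blocks $E(Z,y_1),\dots,E(Z,y_N)$ changes the law of the final state by at most $2N\eta$.
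\end{lemma}
\begin{proof}
Replace the blocks in order. At step $t$, condition on $y_1,\dots,y_{t-1}$ and on the current state. Then $Z$ is uniform on a set whose density is at least $\eta2^{-\sigma}$, except with probability $\eta$. So each step costs at most $2\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Round $s$ up to a sufficiently large integer. It suffices to achieve error $2^{-\sqrt s}$. Let $B=2^{\lceil2\sqrt s\rceil}$ and $\eta=B^{-2}$. All functions of limited independence below are random polynomials over fields of size $2^{2\cdot3^a}$, with truncated outputs. These fields are defined by the explicit irreducible polynomials $x^{2\cdot3^a}+x^{3^a}+1$, and their arithmetic takes linear space.

\begin{enumerate}
\item Use Figure~\ref{fig:hash} with $k=4$ and $B$ groups. By Theorem~\ref{thm:core}, the error is at most $s^{40}/B+2^{-s}$. Store $g$, which takes $O(s)$ bits.

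\item Each group $b$ needs $L+2$ descriptions of $O(s)$ bits. Generate them from an independent $O(s)$-bit seed $z_b$ by Theorem~\ref{thm:tools}(a). This changes the law of the class of each group's assignment by at most $\eta$. These classes determine $f$, so the error is at most $B\eta$.

For fixed $g$, the value of $f$ is now a function of $(z_1,\dots,z_B)$. This function again has all-order width at most $2^s$. Indeed, fixing some of the $z_b$ fixes the assignment to a set of keys that depends only on which $z_b$ are fixed, and only the class of that assignment matters.

\item Set $z_b=E(Z,y_b)$, using Theorem~\ref{thm:tools}(b) with one stored string $Z$ of $O(s)$ bits. By Lemma~\ref{lem:recycle}, the error is at most $2B\eta$. For fixed $g$ and $Z$, we are left with a function of $(y_1,\dots,y_B)$ of all-order width at most $2^s$. Its keys and its values now have only $O(\sqrt s)$ bits.

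\item Set $y_b=h'(b)$, where $h'$ is a second instance of Figure~\ref{fig:hash}. Take $k'=\lceil2\sqrt s\rceil$, and let the number of groups be a power of two in $[4s^{20},8s^{20})$. By Theorem~\ref{thm:core}, the error is at most $8s^{20}2^{-k'}+2^{-s}$. Each function used by $h'$ has a description of $O(k'\sqrt s)=O(s)$ bits. Store its group function $g'$.

\item The remaining descriptions for $h'$ have total length $\poly(s)$. In the order \eqref{eq:order}, they are read by a program of width $2^{O(s)}$. Generate them from one stored $O(s)$-bit seed by Theorem~\ref{thm:tools}(a), with error $\eta$.
\end{enumerate}

The errors sum to $\poly(s)\,2^{-2\sqrt s}\le2^{-\sqrt s}$, and we have stored four strings of $O(s)$ bits. To evaluate $h(i)$, compute in turn $b=g(i)$, $y_b=h'(b)$, $z_b$, the description of $u_b$, the level $j$, the description of $H_{b,j}$, and $H_{b,j}(i)$. Each step takes space $O(s)$ and time $\poly(s)$.
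\end{proof}

\subsection{Constant Evaluation Time}\label{sec:fast}

Here we work on a word RAM with multiplication and $\Theta(\log n)$-bit words.

\begin{theorem}\label{thm:fast}
Fix constants $c,\gamma>0$. Let $\ell=O(\log n)$ and $s=S+\ell+\log n$. There is a family of functions $h:[n]\to\{0,1\}^\ell$ with seeds of $O(s^{1+\gamma})$ bits that $s^{-c}$-fools every function of all-order width at most $2^S$. Each value $h(i)$ is computable in $O(1)$ worst-case time.
\end{theorem}
\begin{proof}
We may assume that $s$ is large and $S\le n\ell$, since otherwise we can store a random function. Use Figure~\ref{fig:hash} with $k=4$ and with $B=\Theta(s^{c+41})$ a power of two. Functions of constant independence on $O(\log n)$-bit strings have $O(\log n)$-bit seeds and constant evaluation time \cite{Dietz}. Trailing zeros can also be counted in constant time \cite{FW}. Store $g$. It remains to give constant-time access to the list \eqref{eq:order}, which has $\poly(s)$ entries and is read with $O(s)$ bits of memory.

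Let $\eta=s^{-c'}$ for a sufficiently large constant $c'$, and let $r=\Theta(s^\gamma)$ be a power of two. Pad the entries to $W=\Theta(\log n)$ bits, with $r2^{-W/2}\le\eta/3$. Let $Z$ be an array of $W$-bit entries with $r$ columns, whose number of rows is a power of two of order $s^{1+\gamma}/W$. A seed $y$ consists of $t$ row indices, for a large constant $t$, and a pairwise independent map $\phi:\{0,1\}^{tW}\to\{0,1\}^W$. The output $E(Z,y)$ has $r$ entries, obtained by applying $\phi$ to each column of the selected rows.

We verify the hypothesis of Lemma~\ref{lem:recycle}. Let $Z$ be uniform on a set of density $2^{-O(s)}$. We split off pieces of this set until less than an $\eta/3$ fraction remains. To find a piece, consider the uniform distribution on the remaining set. Choose a maximal set $U$ of rows that takes some value with probability at least $2^{-|U|(r-1/2)W}$; the empty set qualifies. The piece consists of the remaining arrays with that value on $U$.

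The remaining set has density $2^{-O(s)}$, so $|U|=O(s/W)$. By maximality, within the piece any $q$ rows outside $U$ have joint min-entropy at least $q(r-1/2)W$.

Each sampled row lies in $U$ or repeats an earlier row with probability $O(s^{-\gamma})$. If $t$ is large enough, the number $q$ of distinct sampled rows outside $U$ is thus at least $4$, except with probability $\eta/3$. In these $q$ rows, any $r-1$ columns occupy $q(r-1)W$ bits. So each column has average conditional min-entropy at least $qW/2\ge2W$ given the others. By the leftover hash lemma with side information \cite{DORS}, its image under $\phi$ is $2^{-W/2}$-close to uniform given $\phi$ and the other columns. Summing over the $r$ columns and adding the two exceptional probabilities shows that $E(Z,y)$ is $\eta$-close to uniform.

Lemma~\ref{lem:recycle} now replaces a list of $N$ entries by a stored array and a list of $O(\lceil N/r\rceil)$ entries. With the array fixed, the new list is again read with $O(s)$ bits of memory. After $O(1)$ rounds the list has constant length, and we store it. An entry of each list is computed in constant time from $O(1)$ entries of the next list and $t$ array entries. The total error is at most $s^{-c}$, and the arrays take $O(s^{1+2\gamma})$ bits. Finally, replace $\gamma$ by $\gamma/2$.
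\end{proof}

\section{Lower Bounds}

Standard arguments show that the first three terms in Theorem~\ref{thm:main} are necessary.

\begin{theorem}\label{thm:lower}
Let $S\ge1$ be an integer and $\eps<1/2$. If a family with $d$-bit seeds $\eps$-fools every function of all-order width at most $2^S$, then $d\ge\max\{\min\{S,n\ell\},\ \ell,\ \log n\}$.
\end{theorem}
\begin{proof}
If $d<\min\{S,n\ell\}$, let $f$ output the first $\min\{S,n\ell\}$ bits of its input. The family attains at most half of the possible values. If $d<\ell$, let $f$ indicate whether $x_1$ is a possible value of $h(1)$. If $2^d<n$, the vectors formed by the first bits of $h(1),\dots,h(n)$ span a proper subspace of $\mathbb F_2^n$. Let $f$ be a nonzero parity that vanishes on it. In each case the width is at most $2^S$ and the error is at least $1/2$.
\end{proof}

\section{Streaming Algorithms without a Random Oracle}\label{sec:streams}

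Consider an algorithm that uses $S$ bits of memory and reads $h(i)\in\{0,1\}^\ell$ whenever it processes an update to key $i$. It has no other randomness, and computes its output from its final state. Call it \emph{order-invariant} if, for every $h$, its output is unchanged by all permutations of the stream that keep the updates to each key in order. Any additional short seed chosen at the start can be handled by conditioning on it.

\begin{theorem}\label{thm:stream}
Every order-invariant algorithm can be run without the oracle in $O(S+\ell+\log n+\log^2(1/\delta))$ bits of space. On every stream, the distribution of its output changes by at most $\delta$ in statistical distance.
\end{theorem}
\begin{proof}
Fix the stream, and let $f(h(1),\dots,h(n))$ be the output. Given $I\subseteq[n]$, move the updates to keys in $I$ to the front. Two assignments to $I$ that produce the same memory state after these updates are equivalent. So $f$ has all-order width at most $2^S$, and Theorem~\ref{thm:main} applies.
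\end{proof}

Some algorithms also read $h(i)$ when answering a query about key $i$. If the final state is order-invariant, the pair consisting of that state and $h(i)$ has all-order width at most $2^{S+\ell}$. Taking error $\delta/n$ therefore preserves a union bound over all $n$ queries. This costs $O(S+\ell+\log^2(n/\delta))$ bits.

Now let $a\in\mathbb Z^n$ be defined by $m$ updates of magnitude at most $M$. Indyk's $L_p$ algorithm \cite{Indyk} keeps $O(\eps^{-2})$ inner products of $a$ with rounded $p$-stable vectors. Here $S$ and $\ell$ are $O(\eps^{-2}\log(nmM/\eps))$, so Theorem~\ref{thm:stream} runs it in this much space. Together with the universe reduction in \cite{KNW}, this recovers their space-optimal bound.

As a last example we derandomize the entropy sketch of Clifford and Cosma \cite{CC}.

\begin{corollary}
Suppose that $a\ge0$ and $a\ne0$ at the end of the stream. The entropy $H$ of the distribution $a/|a|_1$ can be estimated to additive error $\eps$, with probability $2/3$, in $O(\eps^{-2}\log(nmM/\eps))$ bits and without a random oracle.
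\end{corollary}
\begin{proof}
Let the $Y_{i,j}$ be independent, maximally skewed $1$-stable variables, normalized so that $\E e^{tY_{i,j}}=t^t$ for $t>0$ \cite{CC}. Maintain $\sum_ia_i$ and $O(\eps^{-2})$ sums $\sum_ia_iY_{i,j}$, and put $y_j=\sum_ia_iY_{i,j}/|a|_1$. With $H$ measured in nats, $\E e^{y_j}=e^{-H}$ and $\E e^{2y_j}=4e^{-2H}$. By Chebyshev's inequality, minus the natural logarithm of the average of the $e^{y_j}$ is $H\pm\eps/2$ with probability $9/10$.

Changing every $Y_{i,j}$ by at most $\eps/2$ changes this estimate by at most $\eps/2$. Each $Y_{i,j}$ is an elementary function of two uniform variables \cite{CMS}. Its value and derivatives are $\poly(n/\eps)$ unless one of those variables is within $1/\poly(n/\eps)$ of an endpoint. Hence, with probability $99/100$, all entries can be generated to the required accuracy from $O(\log(n/\eps))$ random bits each, and stored in that many bits. Clipping larger entries gives a linear sketch with $S,\ell=O(\eps^{-2}\log(nmM/\eps))$. Apply Theorem~\ref{thm:stream} with $\delta=1/10$.
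\end{proof}

When $m=n^{\Theta(1)}$, $M\le\poly(n)$, and $\eps$ is not too small, this is within a factor $O(\log(1/\eps))$ of the $\Omega(\eps^{-2}\log n/\log(1/\eps))$ lower bound of \cite{KNW}.

\end{document}
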